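\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dinf}{\partial_\infty}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\lk}{lk}

\title[The generalized Cannon conjecture]{On the generalized Cannon conjecture in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a hyperbolic group with 3-sphere boundary is virtually the fundamental group of a closed aspherical 4-manifold if its boundary points are separated by 2-sphere limit sets of quasi-convex subgroups, however wild these are. This removes the local flatness hypothesis from a theorem of Bregman and Incerti-Medici. Some hypothesis is necessary: from the recent counterexamples to 4-dimensional surgery and to residual finiteness, we construct a torsion-free hyperbolic group with 3-sphere boundary that is not virtually the fundamental group of a closed aspherical manifold. When the boundary is a 4-sphere, we show that every torsion-free hyperbolic group is such a fundamental group.
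\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cannon's conjecture predicts that a hyperbolic group $G$ whose boundary $\dinf G$ is a 2-sphere acts geometrically on $\mathbb H^3$. Markovic \cite{Mar} proved this when the limit sets of quasi-convex surface subgroups separate the points of $\dinf G$, and Ha\"issinsky \cite{Hai} extended it to all cubulated groups. A proof in general has recently been announced by OpenAI \cite{OC}. In higher dimensions only a topological conclusion is possible. Gromov \cite[p.~192]{Gro} asked whether a torsion-free hyperbolic group with boundary $S^{n-1}$ is the fundamental group of a closed aspherical $n$-manifold, and Bartels--L\"uck--Weinberger \cite{BLW} showed that it is when $n\geq 6$.

For $n=4$, the best result known to us is due to Bregman and Incerti-Medici \cite{BIM}, who adapted Markovic's argument to all $n\neq5$. They realize a finite-index subgroup of $G$ by a manifold, provided that the points of $\dinf G$ are separated by limit sets of quasi-convex subgroups which are \emph{locally flat} $(n-2)$-spheres. They leave open whether flatness is needed. We show that it is not.

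\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group with $\dinf G\cong S^{n-1}$, where $n\geq4$. Suppose that any two distinct points of $\dinf G$ lie in different components of $\dinf G\setminus\dinf H$ for some quasi-convex subgroup $H$ with $\dinf H\cong S^{n-2}$. Then a torsion-free subgroup of finite index in $G$ is the fundamental group of a closed orientable $n$-manifold covered by $\R^n$.
\end{theorem}

The construction of \cite{Mar,BIM} identifies the two sides of each limit set equivariantly, which is where flatness and the Borel conjecture enter. We keep Markovic's idea of treating one family of disjoint limit sets at a time, but we insert an extra piece along each limit set, so that its two sides are never compared. Only their homology then matters. The outcome is a homology manifold, which can be resolved by a theorem of Quinn.

The statement one would most like is Theorem \ref{thm:main} with no hypothesis on subgroups. This is false in dimension 4.

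\begin{theorem}\label{thm:counter}
There are torsion-free hyperbolic groups $G_1$ and $G_2$ with boundary homeomorphic to $S^3$ such that:
\begin{enumerate}
\item $G_1$ is cubulated and is not the fundamental group of a closed aspherical manifold.
\item No finite-index subgroup of $G_2$ is the fundamental group of a closed aspherical manifold.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:counter} rests on recent preprints of OpenAI, whose results we use as stated. Both parts use the failure of 4-dimensional topological surgery \cite{OT,OP}, and part (2) also uses a hyperbolic group that is not residually finite \cite{OR}. Independently of these preprints, our proof shows that a positive answer to Gromov's question for $n=4$, even for cubulated groups, would imply the surgery conjecture. Theorems \ref{thm:main} and \ref{thm:five} do not depend on them.

The closest earlier result is in \cite{OP}, where Davis's reflection trick \cite{Dav} produces a 4-dimensional Poincar\'e duality group with no manifold model. That theorem asserts neither hyperbolicity nor a spherical boundary, and it does not address finite-index subgroups. We apply the reflection trick instead to Freedman's actions of free groups on $S^3$ \cite{Fre}. Part (2) needs a further construction, because Krushkal \cite{Kru} showed that the canonical surgery problems can be solved in a double cover.

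In dimension 5, which is excluded in both \cite{BLW} and \cite{BIM}, no hypothesis on subgroups is required. This was expected, and our proof adapts the stabilization method of Ferry--L\"uck--Weinberger \cite{FLW}.

\begin{theorem}\label{thm:five}
Let $G$ be a torsion-free hyperbolic group. If $\dinf G\cong S^4$, then $G$ is the fundamental group of a closed aspherical $5$-manifold. If $\dinf G\cong S^3$, then $G\times\Z$ is.
\end{theorem}

Together with \cite{CJ,Gab} for $n=2$, \cite{OC} for $n=3$ and \cite{BLW} for $n\geq6$, this settles Gromov's question in every dimension.

\begin{corollary}
Let $n\geq2$. If $n\neq4$, every torsion-free hyperbolic group with boundary $S^{n-1}$ is the fundamental group of a closed aspherical $n$-manifold. If $n=4$, this fails even after passing to finite-index subgroups.
\end{corollary}

We do not know whether $G_2$ can be chosen cubulated. Nor do we know whether the passage to finite index in Theorem \ref{thm:main} is necessary when $n=4$ and $G$ is torsion-free.

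\subsection{Overview of the paper}
Section \ref{sec:prelim} collects the results we use and relates manifold models to surgery. Section \ref{sec:main} proves Theorem \ref{thm:main}. Section \ref{sec:refl} shows that the reflection trick turns certain actions on $S^3$ into hyperbolic groups with boundary $S^3$. We prove Theorem \ref{thm:counter} in Section \ref{sec:counter} and Theorem \ref{thm:five} in Section \ref{sec:five}.

\section{Preliminary reductions}\label{sec:prelim}

Manifolds are topological, and proper means properly discontinuous. A family of subsets of a compact metric space is \emph{null} if, for each $\varepsilon>0$, only finitely many members have diameter greater than $\varepsilon$. In a hyperbolic group $G$, a family of uniformly quasi-convex subsets is null in $G\cup\dinf G$ if each ball meets only finitely many of them. This applies to the cosets of a quasi-convex subgroup.

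\subsection{Disjoint families of walls}
Suppose $\dinf G\cong S^{n-1}$ with $n\geq4$. A \emph{wall} is the limit set of a quasi-convex subgroup with boundary $S^{n-2}$. Its complement has two components, whose closures are its \emph{sides}. A wall \emph{separates} a set that meets both components.

\begin{lemma}\label{lem:families}
Under the hypotheses of Theorem \ref{thm:main}, there are a torsion-free finite-index subgroup $\wh G\leq G$ and $\wh G$-invariant null families of walls $\E_1,\dots,\E_k$ such that the walls in each $\E_i$ are pairwise disjoint, and every pair of distinct points is separated by a wall in some $\E_i$.
\end{lemma}

\begin{proof}
Separation by a fixed wall is an open condition on pairs, and $G$ acts cocompactly on distinct triples. So finitely many $G$-orbits of walls separate all pairs. By \cite{BW}, $G$ is cubulated. By \cite{Ago}, it is virtually torsion-free and its quasi-convex subgroups are separable.

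Let $\lambda$ represent one of these orbits, and let $H$ be its stabilizer, which is quasi-convex with limit set $\lambda$. The elements $g\notin H$ with $g\lambda\cap\lambda\neq\emptyset$ form finitely many double cosets of $H$ \cite{GMRS}. By separability, some finite-index subgroup contains $H$ and misses these double cosets. Let $\wh G$ be a torsion-free normal subgroup of finite index contained in all the subgroups so obtained. Take the $\E_i$ to be the $\wh G$-orbits of our walls.
\end{proof}

\subsection{Homology manifolds and cell-like maps}
An ENR is a Euclidean neighborhood retract. It is a \emph{homology $n$-manifold} if it has the local homology of $\R^n$ at every point. A \emph{resolution} is a proper cell-like map onto it from an $n$-manifold. A resolution is a homotopy equivalence.

\begin{theorem}[Quinn \cite{Q1,Q2}]\label{thm:quinn}
A connected homology $n$-manifold with $n\geq4$ has an integer index, which can be computed in any nonempty connected open subset. The index is $1$ if and only if a resolution exists. In particular, a resolution exists if some open subset is homeomorphic to $\R^n$. It can be chosen to be a homeomorphism over any given open subset that is a manifold.
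\end{theorem}

\begin{theorem}[{\cite{BM}, \cite[\S2]{BLW}}]\label{thm:Z}
Let $G$ be torsion-free hyperbolic with $\dinf G\cong S^{n-1}$.
\begin{enumerate}
\item $G$ is an $n$-dimensional Poincar\'e duality group with a finite classifying space.
\item If $G$ acts freely, properly and cocompactly on a contractible ENR $E$, then $E\cup\dinf G$ is a compact contractible ENR. The boundary is a $Z$-set in it, and $G$ acts on it as a convergence group.
\item If a homology $m$-manifold is compactified to an ENR by a $Z$-set $N$ that is an $(m-1)$-manifold, then attaching an exterior collar $N\times[0,\infty)$ gives a homology $m$-manifold.
\end{enumerate}
\end{theorem}

When $n\geq4$, the space $E$ in (2) is simply connected at infinity. If it is a manifold, it is therefore homeomorphic to $\R^n$, by theorems of Stallings, Siebenmann and Freedman.

In dimension 3, a proper cell-like map between manifolds can be approximated by homeomorphisms \cite{Arm}. Combined with Brown's theorem \cite{Bro}, this gives the first part of the next lemma.

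\begin{lemma}\label{lem:three}
\begin{enumerate}
\item The inverse limit of a sequence of $3$-spheres and cell-like maps is a $3$-sphere, and its projections are cell-like.
\item A map $S^3\to S^3$ is cell-like if all its point inverses have the mod $2$ \v Cech cohomology of a point.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of (2)]
By Wright \cite{Wri}, all but finitely many point inverses of such a map are cellular. The map is thus cell-like over a small punctured ball around an exceptional value, so the preimage of this punctured ball is homeomorphic to $S^2\times\R$. The exceptional point inverse is then a nested intersection of regions bounded by tame 2-spheres. These regions are balls.
\end{proof}

\subsection{Actions on $S^3$ and the surgery conjecture}
Let a torsion-free hyperbolic group $K$ act freely, properly and cocompactly on a locally compact metrizable space $\Omega$. Its \emph{canonical compactification} is $\Omega\cup\dinf K$, where for points $c_i$ in a compact subset of $\Omega$ we have $k_ic_i\to\xi\in\dinf K$ if and only if $k_i\to\xi$.

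\begin{definition}
A \emph{$K$-sphere} is a canonical compactification $S=\Omega\cup\dinf K$ that is homeomorphic to $S^3$. If $F$ is a finitely generated free group, an $F$-sphere \emph{bounds} if $\Omega$ is equivariantly the boundary of a contractible 4-manifold with a free, proper, cocompact $F$-action.
\end{definition}

\begin{theorem}[Freedman, OpenAI]\label{thm:bad}
There are a finitely generated free group $F$ and an $F$-sphere $S_F=\Omega_F\cup\dinf F$ that does not bound. The quotient $\Omega_F/F$ is orientable.
\end{theorem}

This combines two results. First, the boundary of each atomic surgery problem of \cite{CF} is a closed orientable 3-manifold with an epimorphism from its fundamental group to a free group $F$. Freedman \cite{Fre} shows that the end compactification of the corresponding cover is $S^3$. If all these $F$-spheres bound, then the atomic problems are solvable, and hence so is every 4-dimensional topological surgery problem with vanishing obstruction; see \cite{CF,Fre} and \cite[Chapter 12]{FQ}.

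Second, the marked chamber proposition of \cite[\S2]{OP}, which relies on \cite{OT}, provides a compact oriented smooth 4-manifold $D$ with the following properties. It is homotopy equivalent to a wedge of circles and 2-spheres, and $\pi_2(D)$ has a hyperbolic basis of framed immersed spheres. Attaching 3-cells along this basis gives a Poincar\'e pair $(P,\partial D)$, with $P$ homotopy equivalent to a graph. No compact oriented 4-manifold with boundary $\partial D$ is homotopy equivalent to $P$ compatibly with the map from $\partial D$. The framings make $D$ stably parallelizable, so $(D,\partial D)\to(P,\partial D)$ is a surgery problem with vanishing obstruction and no solution.

We fix $F$, $S_F$ and $\Omega_F$ for the rest of the paper.

\begin{proposition}\label{prop:restrict}
Let $G$ be torsion-free hyperbolic with $\dinf G\cong S^3$. Suppose $F$ embeds in $G$ as a quasi-convex subgroup so that $\dinf G\setminus\dinf F$ is equivariantly homeomorphic to $\Omega_F$. Then $G$ is not the fundamental group of a closed aspherical manifold.
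\end{proposition}

\begin{proof}
Suppose $N$ is such a manifold. By Theorem \ref{thm:Z}, it has dimension 4, and $F$ acts freely and properly on the contractible ENR $(\wt N\cup\dinf G)\setminus\dinf F$. Put $M=\Omega_F/F$. Attaching $M\times[0,\infty)$ to the quotient gives a homology 4-manifold.

Choose a resolution that is a homeomorphism over $M\times(0,\infty)$, and cut it along $M\times\{1\}$. We obtain an aspherical 4-manifold $V$ with $\pi_1(V)=F$ and $\partial V=M$, whose universal cover has boundary $\Omega_F$. Since $H_3(V;\Z/2)=0$, we have $H_4(V,M;\Z/2)\neq0$, so $V$ is compact. Thus $S_F$ bounds, a contradiction.
\end{proof}

We will verify the hypothesis of this proposition with the following lemma.

\begin{lemma}\label{lem:transport}
Let $f\colon S\to S'$ be an $F$-equivariant cell-like map of $3$-spheres. Let $\Lambda'\subset S'$ be closed and invariant, and put $\Lambda=f^{-1}(\Lambda')$. If one of $S\setminus\Lambda$ and $S'\setminus\Lambda'$ is equivariantly homeomorphic to $\Omega_F$, then so is the other.
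\end{lemma}

\begin{proof}
The map between the two complements is a proper equivariant surjection. So $F$ acts properly and cocompactly on both, and freely because it is torsion-free. The induced map of quotients is a cell-like map of closed 3-manifolds, hence homotopic to a homeomorphism. Lifting the homotopy gives an equivariant homeomorphism.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In this section $G$ is torsion-free and $S=\dinf G\cong S^{n-1}$, with $n\geq4$.

\subsection{Fillings}
The next lemma is our substitute for local flatness.

\begin{lemma}\label{lem:side}
Let $A$ be a side of a wall $\lambda$, and let $C\subset\lambda$ be closed. Then $A$ is an ENR, $H_*(A,A\setminus C)=0$, and $A\setminus C$ is acyclic.
\end{lemma}

\begin{proof}
Let $A'$ be the other side. Since $A\cup A'$ and $A\cap A'$ are ENRs, so are $A$ and $A'$. By Alexander duality both components of $S\setminus\lambda$ are acyclic, and hence so are their complements $A'$ and $A$. The Mayer--Vietoris boundary map therefore takes the fundamental class of $S$ to that of $\lambda$. Consider the exact sequence
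\[
\cdots\to H_i(A,A\setminus C)\oplus H_i(A',A'\setminus C)\to H_i(S,S\setminus C)\xrightarrow{\ \partial\ }H_{i-1}(\lambda,\lambda\setminus C)\to\cdots.
\]
Cap product with the fundamental classes identifies the source and target of $\partial$ with $\check H^{n-1-i}(C)$. By naturality it identifies $\partial$ with the identity, up to sign. So $H_*(A,A\setminus C)=0$, and $A\setminus C$ is acyclic because $A$ is.
\end{proof}

\begin{definition}
Let $K\leq G$, and let $\Lambda\subset S$ be closed and $K$-invariant. A \emph{filling} of $(K,\Lambda)$ is a contractible ENR $Y$, with a proper $K$-action and a closed equivariant embedding $S\setminus\Lambda\subset Y$, such that:
\begin{enumerate}
\item $H_*(Y,Y\setminus\{y\})=0$ for $y\in S\setminus\Lambda$.
\item $Y$ has the local homology of $\R^n$ at every other point.
\item Some open subset of $Y$ is homeomorphic to $\R^n$.
\end{enumerate}
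\end{definition}

\subsection{Gluing fillings along a tree}
Fix $(K,\Lambda)$ and a nonempty $K$-invariant null family $\E$ of pairwise disjoint walls, each of which separates $\Lambda$. A wall of small diameter has a side of small diameter. So only finitely many walls of $\E$ lie between two given ones, and $\E$ is the edge set of a dual tree $T$.

For an edge $e$ at a vertex $v$, let $A(v,e)$ be the side of $e$ facing away from $v$. For fixed $v$ these sides are pairwise disjoint. Let
\[R_v=S\setminus\bigcup_{e\ni v}\inte A(v,e),\]
and let $R_e$ be the wall $e$ itself. For a vertex or edge $x$, let $K_x$ be its stabilizer in $K$ and put $\Lambda_x=\Lambda\cap R_x$. Since $A(v,e)\cap R_v=R_e$, we have
\begin{equation}\label{eq:side}
A(v,e)\setminus\Lambda_v=A(v,e)\setminus\Lambda_e.
\end{equation}

\begin{lemma}\label{lem:locfin}
The sets $R_v\setminus\Lambda$ form a locally finite cover of $S\setminus\Lambda$. For each $v$, the sides $A(v,e)$ form a locally finite family in $S\setminus\Lambda_v$.
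\end{lemma}

\begin{proof}
Fix a vertex $v_0$. For $v\neq v_0$, let $A_v\supset R_v$ be the side of the last edge of $[v_0,v]$ that faces away from $v_0$. The opposite sides all contain $R_{v_0}$, which has positive diameter, so the $A_v$ form a null family. Each meets $\Lambda$, so they are locally finite in $S\setminus\Lambda$. A point outside $\Lambda$ thus lies in finitely many $A_v$. It belongs to $R_v$ for the furthest such $v$ from $v_0$, or to $R_{v_0}$ if there is none. This proves the first claim.

The sides $A(v_0,e)$ are among the $A_v$, and each meets both $\Lambda$ and $R_{v_0}$. They therefore accumulate only on $\Lambda_{v_0}$.
\end{proof}

\begin{proposition}\label{prop:glue}
If $(K_x,\Lambda_x)$ has a filling for every vertex and every edge $x$ of $T$, then $(K,\Lambda)$ has a filling.
\end{proposition}

\begin{proof}
Choose fillings $Y_x$ for orbit representatives and translate them. Then $K$ acts on $\bigsqcup_xY_x$ compatibly with its action on $S$. For each edge $e$ at a vertex $v$, the set \eqref{eq:side} is a closed subset of both $Y_v$ and $Y_e$, and we identify its two copies. Let $Y$ be the resulting $K$-space. Thus if $e$ joins $v$ to $w$, then $Y_e$ is glued to $Y_v$ along one side of the wall $e$ and to $Y_w$ along the other.

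By Lemma \ref{lem:locfin}, the pieces $Y_x$ form a locally finite closed cover of $Y$. Each point has a neighborhood contained in $Y_v\cup Y_e\cup Y_w$ for some edge $e=[v,w]$. The gluing sets are ENRs, so $Y$ is an ENR. The action is proper, because a compact set meets finitely many pieces and each $K_x$ acts properly on $Y_x$.

Two regions $R_v$ and $R_w$ meet only when $v$ and $w$ are joined by an edge $e$, and then they meet in $R_e$. So the subsets $R_v\setminus\Lambda\subset Y_v$ fit together in $Y$ exactly as they do in $S$. By Lemma \ref{lem:locfin}, they form a closed equivariant copy of $S\setminus\Lambda$.

We next compute the local homology. Condition (3) is inherited from the pieces, and so are (1) and (2) at points that lie in only one piece. There are two other cases.
\begin{itemize}
\item Suppose $y$ lies in the interior of a glued side. Near $y$, two spaces with zero local homology are glued along a copy of $\R^{n-1}$. By Mayer--Vietoris, $Y$ has the local homology of $\R^n$ at $y$.
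\item Suppose $y\in R_e\setminus\Lambda$, where $e=[v,w]$. Then $Y_v$, $Y_e$ and $Y_w$ have zero local homology at $y$. So do both gluing sets, by Lemma \ref{lem:side} with $C=\{y\}$. Two applications of Mayer--Vietoris give $H_*(Y,Y\setminus\{y\})=0$.
\end{itemize}

Finally, build $Y$ by adding the pieces one at a time, moving outwards in the barycentric subdivision of $T$. Each step attaches a contractible ENR along a set of the form \eqref{eq:side}. This set is acyclic by Lemma \ref{lem:side}, and in particular connected. By van Kampen and Mayer--Vietoris, each finite union is simply connected and acyclic. Hence $Y$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace $G$ by the subgroup $\wh G$ of Lemma \ref{lem:families}. We claim that $(K,\Lambda)$ has a filling whenever $\Lambda$ contains the fixed points of all nontrivial elements of $K$. We induct on the number of indices $i$ for which some wall of $\E_i$ separates $\Lambda$.

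If there is no such index, then $\Lambda$ has at most one point, so $K$ is trivial. The cone on $S$, with $\Lambda$ removed, is a filling.

Otherwise choose such an $i$, and let $\E$ consist of the walls of $\E_i$ that separate $\Lambda$. Each $R_x$ is closed, infinite and $K_x$-invariant. By north--south dynamics, it contains the fixed points of the nontrivial elements of $K_x$, and hence so does $\Lambda_x$. No wall of $\E_i$ separates $\Lambda_x$, and any wall separating $\Lambda_x$ also separates $\Lambda$. By induction each $(K_x,\Lambda_x)$ has a filling, and Proposition \ref{prop:glue} proves the claim.

Let $Y$ be a filling of $(G,S)$. Then $Y/G$ is an aspherical homology $n$-manifold with an open Euclidean subset. By Theorem \ref{thm:quinn}, it is homotopy equivalent to an $n$-manifold $M$ without boundary. Since $H_n(G;\Z/2)\neq0$, this manifold is closed. Its universal cover is $\R^n$, by the remark following Theorem \ref{thm:Z}. Passing to a double cover if necessary makes $M$ orientable.
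\end{proof}

\section{Reflection groups with spherical boundary}\label{sec:refl}

A simplicial complex is \emph{flag-no-square} if it is flag and has no induced 4-cycle. Every 3-dimensional complex has such a subdivision \cite{PS}, and the property passes to covering spaces.

Throughout this section, $K$ is a torsion-free hyperbolic group and $L$ is a regular $K$-cover of a finite 3-dimensional flag-no-square complex. Let $W$ be the right-angled Coxeter group generated by the vertices of $L$, and put
\[\Gamma=W\rtimes K.\]
Let $\Sigma$ be the Davis complex of $W$. It is a complete CAT(0) cube complex with vertex set $W$, and all its vertex links are $L$. It is not locally finite. The group $\Gamma$ acts on $\Sigma$ with finitely many orbits of cubes and finite edge stabilizers, and $K$ is the stabilizer of the vertex $o=1$.

The \emph{chamber} $Q$ is the closure of the component containing $o$ of the complement of the hyperplanes. For a hyperplane $h$, let $\Gamma_h$ be the set of $\gamma\in\Gamma$ such that $h$ separates $\gamma o$ from $o$.

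\subsection{The group and its boundary}

\begin{lemma}\label{lem:gamma}
\begin{enumerate}
\item $\Gamma$ is hyperbolic and $K$ is quasi-convex.
\item $K$ lies in a torsion-free subgroup of finite index in $\Gamma$.
\item $\dinf\Gamma$ is the disjoint union of the sets $w\dinf K$, for $w\in W$, and of one point for each geodesic ray in $\Sigma$ from $o$. This point is the limit of the elements $w$ whose chambers $wQ$ meet the ray.
\item The sets $\Gamma_h$ form a null family in $\Gamma\cup\dinf\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since its links have no induced 4-cycles, $\Sigma$ is Gromov hyperbolic. Each edge lies in finitely many squares, and an embedded circuit bounds a disk whose area is bounded in terms of its length. So each edge lies in finitely many circuits of each length. Thus $\Gamma$ is hyperbolic relative to $K$ \cite{Bow}. As $K$ is hyperbolic, so is $\Gamma$, and $K$ is quasi-convex \cite{Osi}.

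(2) Map $\Gamma$ to the $\Z/2$-vector space on the vertices of $L/K$, killing $K$ and sending each vertex to its orbit. A finite subgroup lies in $W$, so it is conjugate into the subgroup generated by a simplex. That subgroup injects, so the kernel is torsion-free.

(3) The relative boundary of $(\Gamma,K)$ is $W\sqcup\dinf\Sigma$ \cite{Bow}. It is obtained from $\dinf\Gamma$ by collapsing each $w\dinf K$ to the point $w$ \cite{Tra}. The points of $\dinf\Sigma$ correspond bijectively to the rays from $o$. The last assertion follows because the cosets $wK$ form a null family.

(4) Generate $\Gamma$ by generators of $K$ and finitely many vertices of $L$. The orbit map then sends each edge of the Cayley graph to a vertex or an edge of $\Sigma$. The hyperplane dual to $[o,s]$ is convex, and the finitely generated subgroup $W_{\lk s}$ acts on it properly and cocompactly. So $W_{\lk s}$ is undistorted in $\Gamma$, hence quasi-convex. Since edge stabilizers are finite, the edges of the Cayley graph that cross this hyperplane lie at finite Hausdorff distance from $W_{\lk s}$.

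There are finitely many orbits of hyperplanes, so the frontiers of the sets $\Gamma_h$ are uniformly quasi-convex. Hence so are the sets themselves. Each $\gamma$ lies in only finitely many $\Gamma_h$, and (4) follows.
\end{proof}

The following theorem is modeled on the description of boundaries as inverse limits in \cite{DJ}.

\begin{theorem}\label{thm:sphere}
Suppose $L$ triangulates $\Omega$, where $S=\Omega\cup\dinf K$ is a $K$-sphere. Then $\dinf\Gamma\cong S^3$. Moreover, there is a $K$-equivariant cell-like map $\dinf\Gamma\to S$ under which each point of $\dinf K$ is its own full preimage.
\end{theorem}

\begin{proof}
\emph{Step 1: Approximating spheres.}
The chamber $Q$ is convex. It is a cone with vertex $o$ over its frontier, which we identify radially with $L=\Omega$. The hyperplane dual to $[o,s]$ meets $Q$ in the \emph{mirror} $Q_s$, which is the star of $s$ in the barycentric subdivision of $L$. Let $\wh Q\supset Q$ be the cone on $S$. It is a 4-ball.

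Call $u$ a \emph{prefix} of $w$ if it lies on a shortest edge path from $o$ to $w$. Enumerate $W=\{w_1,w_2,\dots\}$ so that each element comes after its other prefixes, and put $C_m=w_1Q\cup\dots\cup w_mQ$. Let $Z_m$ be the union of the frontier of $C_m$ with the sets $w_i\dinf K$ for $i\leq m$. We topologize it as a subspace of $w_1\wh Q\cup\dots\cup w_m\wh Q$. Thus $Z_1=S$.

Let $m>1$ and $w=w_m$. The vertices $s$ for which $ws$ is shorter than $w$ span a simplex of $L$, and $B=wQ\cap C_{m-1}$ is the union of the corresponding mirrors $wQ_s$ \cite{Dav}. This union is a regular neighborhood of the simplex, hence a PL 3-ball. The space $Z_m$ is obtained from $Z_{m-1}$ by replacing $B$ with the complementary ball $B'=wS\setminus\inte B$. By induction, $Z_m\cong S^3$.

\smallskip
\emph{Step 2: Bonding maps.}
A geodesic from $o$ meets each hyperplane at most once, and it crosses there unless it ends. So if $y\in uQ$ strictly precedes $x\in u'Q$ on such a geodesic, then $u$ is a prefix of $u'$. It follows that the geodesic meets $C_m$ in an initial segment and meets the frontier of $C_m$ at most once.

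For $x\in wQ$, let $r(x)$ be the unique point of $[o,x]\cap B$. This depends continuously on $x$. If the direction of $x$ at $w$ is at distance at least $\pi$ from the direction of $o$, then $[o,x]$ passes through $w$, and $r(x)=r(w)$. This covers all directions outside a compact subset of $L$. So $r$ extends to a retraction $r\colon w\wh Q\to B$ that is constant on the cone over a neighborhood of $w\dinf K$. Contract the directions near $w\dinf K$ radially, using a cutoff function, and then slide along geodesics towards $o$. This is a deformation retraction of $w\wh Q$ onto $B$ during which the value of $r$ does not change.

Let $U\subset B$ be relatively open, and put $V=r^{-1}(U)$. Then $V$ is a 4-manifold whose boundary is the union of $U$ and $V\cap B'$, and it properly deformation retracts to $U$. Poincar\'e--Lefschetz duality gives
\[H_i(V,V\cap B')\cong H^{4-i}_c(V,U)=0.\]
Taking $U$ small and contractible, we see that each point inverse of $r|_{B'}$ has arbitrarily small acyclic neighborhoods in $B'$. Define $f_m\colon Z_m\to Z_{m-1}$ to be $r$ on $B'$ and the identity elsewhere. By Lemma \ref{lem:three}, $f_m$ is cell-like, the inverse limit $Z$ is a 3-sphere, and $Z\to Z_1=S$ is cell-like.

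\smallskip
\emph{Step 3: Identifying the limit.}
Let $(x_m)\in Z$. If some $x_m$ is $w\xi$ with $\xi\in\dinf K$, then so are all later terms, and the earlier terms are determined by $w\xi$. Otherwise the segments $[o,x_m]$ increase. Their union is an infinite ray, because $\Sigma$ is complete and is covered by the interiors of the $C_m$. Conversely, each ray from $o$ and each point $w\xi$ defines a point of $Z$. Lemma \ref{lem:gamma}(3) therefore gives a bijection $\Phi\colon Z\to\dinf\Gamma$. Since $Z$ is compact, it remains to prove that $\Phi$ is continuous.

Say that $z=(x_m)$ \emph{meets} a hyperplane $h$ if some segment $[o,x_m]$ with $x_m\in\Sigma$ does. In that case $\Phi(z)$ lies in the closure of $\Gamma_h$. Suppose first that $z$ is a ray. It meets infinitely many hyperplanes $h$. For each of them some $x_m$ lies strictly beyond $h$, so all points of $Z$ near $z$ also meet $h$. Continuity at $z$ follows from Lemma \ref{lem:gamma}(4).

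Now suppose $z$ corresponds to $w\xi$, with $w=w_m$. A small neighborhood of $w\xi$ in $Z_m$ consists of nearby points of $w\dinf K$ and of points in mirrors $wQ_s$ with $s$ close to $\xi$. Each point of the first kind has a single preimage in $Z$, which $\Phi$ sends to the same point of $w\dinf K$. A point of $Z$ lying over $wQ_s$ meets the hyperplane $h$ dual to $[w,ws]$. Write $s=ks_0k^{-1}$, with $k\in K$ and $s_0$ in a fixed finite set of vertices. Then $wks_0\in\Gamma_h$, and $k\to\xi$ as $s\to\xi$. By Lemma \ref{lem:gamma}(4), the closure of $\Gamma_h$ converges to $w\xi$. So $\Phi$ is continuous at $z$.

The resulting map $\dinf\Gamma\cong Z\to S$ is the identity on $\dinf K$. It sends every other point to the place where the corresponding geodesic from $o$ leaves $Q$, which lies in $\Omega$. It is therefore $K$-equivariant and has the required preimages.
\end{proof}

\subsection{A CAT(0) model}
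Suppose that $K$ also acts freely and cocompactly on a CAT(0) piecewise Euclidean simplicial complex $X$. Suppose each vertex $s$ of $L$ is equivariantly assigned a closed simplex $A_s$ of $X$, in such a way that adjacent vertices receive nested simplices. For a simplex $\sigma$ of $L$, put $A_\sigma=\bigcap_{s\in\sigma}A_s$, and put $A_\emptyset=X$. Each cube of $\Sigma$ has a type, which is a possibly empty simplex of $L$. Let $Y\subset\Sigma\times X$ be the union of the products $c\times A_\sigma$, where $c$ is a cube of type $\sigma$. A model of this kind, over a tree, is also used in \cite{OP}.

\begin{lemma}\label{lem:cat}
The complex $Y$ is CAT(0), and $\Gamma$ acts on it geometrically.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on $X$ through $K$. Each point of $X$ lies in only finitely many $A_s$, so $Y$ is locally finite. There are finitely many orbits of cells, with finite stabilizers. The projection to $\Sigma$ has contractible fibers and is a product over each open cube, so $Y$ is simply connected.

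Near a vertex, $Y$ is isometric to $\bigcup_\sigma[0,1]^\sigma\times A_\sigma$, where $\sigma$ runs over the empty simplex and the simplices of a finite full subcomplex of $L$. It suffices to show that this space is CAT(0). Start with $X$ and add the vertices $s$ in order of nonincreasing $\dim A_s$. Adding $s$ attaches $Y_s\times[0,1]$ along
\[Y_s=\bigcup_\sigma[0,1]^\sigma\times A_s,\]
where $\sigma$ now runs over the simplices of $\lk s$ already present, including the empty one.

The space built so far has a 1-Lipschitz retraction to $Y_s$: project $X$ onto the convex set $A_s$, and set the coordinates outside $\lk s$ to zero. The image lies in $Y_s$ because $L$ is flag. By induction $Y_s$ is convex, and Reshetnyak's gluing theorem \cite[II.11.1]{BH} completes the step.
\end{proof}

\section{Counterexamples in dimension four}\label{sec:counter}

\subsection{The cubulated example}

\begin{proof}[Proof of Theorem \ref{thm:counter}(1)]
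Let $X$ be a Cayley tree of $F$. Triangulate $\Omega_F/F$ finely enough that there is an equivariant simplicial map $\varphi$ from $\Omega_F$ to the barycentric subdivision of $X$. Let $L$ be the lift of a flag-no-square subdivision, and apply Section \ref{sec:refl} with $K=F$. Let $A_s$ be the smallest simplex of $X$ containing $\varphi(s)$. Adjacent vertices receive nested simplices, so by Lemma \ref{lem:cat}, $\Gamma$ acts geometrically on a CAT(0) cube complex.

Let $G_1\leq\Gamma$ be a torsion-free finite-index subgroup containing $F$. By Theorem \ref{thm:sphere}, $\dinf G_1\cong S^3$. By the same theorem and Lemma \ref{lem:transport}, $\dinf G_1\setminus\dinf F$ is equivariantly homeomorphic to $\Omega_F$. Now apply Proposition \ref{prop:restrict}.
\end{proof}

\subsection{Actions of 2-dimensional groups on $S^3$}
For the second example, we will place $F$ inside every finite-index subgroup. We use the following input.

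\begin{theorem}[{OpenAI \cite[\S\S1--2]{OR}}]\label{thm:nonrf}
There is a finite Euclidean triangle complex, all of whose vertex links have girth greater than $2\pi$, whose fundamental group $K$ is torsion-free, hyperbolic and not residually finite.
\end{theorem}

From now on $K$ is this group. After subdivision, the complex is simplicial and its universal cover $X$ is CAT(0). Since $X$ is 2-dimensional, $\dim\dinf K\leq1$ \cite{BM}.

\begin{proposition}\label{prop:Ksphere}
There is a $K$-sphere on which $K$ acts as a convergence group.
\end{proposition}

\begin{proof}
We make all choices in $X/K$ and lift them. For each vertex $v$ of $X$, embed the graph $\lk(v,X)$ in an oriented $S^3$, and let $L_v$ be its exterior. Choose a meridian circle in $\partial L_v$ for each triangle $\tau$ at $v$. These circles cut $\partial L_v$ into planar surfaces, one for each edge $e$ at $v$.

For each edge $e=[v,v']$, identify the corresponding surfaces in $L_v$ and $L_{v'}$ by an orientation-reversing PL homeomorphism that matches circles belonging to the same triangle. Call the resulting surface $L_e$. The three identifications around a triangle $\tau$ compose to an orientation-preserving homeomorphism of a circle. After an isotopy we may assume it is the identity, and we call the circle $L_\tau$. We obtain a polyhedron $L=\bigcup_vL_v$ in which $L_\rho=\bigcap_{v\in\rho}L_v$ for every simplex $\rho$ of $X$.

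Triangulate $L/K$ so that the $L_\rho$ are subcomplexes. Subdivide barycentrically, and then pass to a flag-no-square subdivision. Let $A_s$ be the largest simplex $\rho$ with $s\in L_\rho$. Because of the barycentric subdivision, each $L_\rho$ is full and adjacent vertices receive nested simplices. So Lemma \ref{lem:cat} gives a CAT(0) complex $Y$. The link of its vertex $(w,v)$ is
\[\bigcup_{\rho\ni v}L_\rho*\lk(v,\rho).\]
Split each arc $\lk(v,\tau)$ at its midpoint. The terms with $\rho\neq v$ then assemble into the cones on the 2-spheres obtained by capping off the surfaces $L_e$, glued to each other along the caps. This is the regular neighborhood that was removed to form $L_v$. The link is therefore a PL 3-sphere, and $Y$ is a PL 4-manifold.

The visual boundary of a CAT(0) piecewise Euclidean PL 4-manifold is $S^3$ \cite[Theorem 3b.2]{DJ}. Hence the hyperbolic group $\Gamma=W\rtimes K$ has boundary $S^3$. Its quasi-convex subgroup $K$ acts properly and cocompactly on $\dinf\Gamma\setminus\dinf K$ \cite{Swe}. The convergence property shows that $\dinf\Gamma$ is the canonical compactification of this set.
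\end{proof}

\subsection{Inserting the free group}
Fix a $K$-sphere $S=\Omega\cup\dinf K$ as in Proposition \ref{prop:Ksphere}. Let $R\neq1$ be the intersection of the finite-index subgroups of $K$. It acts on $S$ preserving orientation.

\begin{lemma}\label{lem:ball}
The group $F$ embeds in $R$ as a quasi-convex subgroup of $K$, in such a way that $S$ is a union of two $F$-invariant $3$-balls $B,B'$ with common boundary and the following properties.
\begin{enumerate}
\item $B\cap\dinf K=\dinf F\subset\partial B$.
\item $B$ and $B'$ are the canonical compactifications of the universal covers of orientable handlebodies with fundamental group $F$.
\item The balls $gB$, for $gF\in K/F$, are pairwise disjoint and form a null family.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the rank of $F$. The normal subgroup $R$ is not cyclic, so it contains a free subgroup of rank two that is malnormal and quasi-convex in $K$ \cite[Theorem C]{Kap}. It therefore contains one of rank $2r$, say with basis $u_1,c_1,\dots,u_r,c_r$. For any $N$, the elements $x_i=u_i^Nc_iu_i^N$ freely generate a free factor of this subgroup. The factor is again malnormal and quasi-convex in $K$, and we identify it with $F$.

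As $N\to\infty$, the elements $x_i$ and $x_i^{-1}$ converge to the two fixed points of $u_i$. So for large $N$ there are $2r$ disjoint tame balls $B_i^\pm$ with $x_i(S\setminus\inte B_i^-)=B_i^+$. As for a Schottky group, the quotient $(S\setminus\dinf F)/F$ is $\#^r(S^1\times S^2)$, with a system of $r$ spheres coming from the $\partial B_i^\pm$.

Choose a tame wedge of $r$ circles in this quotient such that the $i$-th circle crosses the $i$-th sphere once and misses the others. Since $\dim\dinf K\leq1$, the set $\dinf K$ separates no connected open set and is nowhere dense in each sphere. We may therefore choose the wedge inside $\Omega/F$. By general position, we may also assume that it embeds in $\Omega/K$. Let $H$ be a regular neighborhood that embeds in $\Omega/K$, and let $H'$ be the closure of its complement in $(S\setminus\dinf F)/F$.

Cutting $H'$ along the spheres gives the exterior in $S^3$ of $2r$ balls joined by a tree, which is a ball. So both $H$ and $H'$ are handlebodies with fundamental group $F$. Let $B$ and $B'$ be the closures of their preimages in $S$. These are the canonical compactifications of their universal covers, hence 3-balls, and (1) and (2) hold.

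For $g\notin F$, malnormality gives $g\dinf F\cap\dinf F=\emptyset$. Since $H$ embeds in $\Omega/K$, it follows that $gB\cap B=\emptyset$. The translates are null because the cosets $gF$ are.
\end{proof}

\begin{proposition}\label{prop:insert}
There is a $K$-sphere $S'$ such that $S'\setminus\dinf F$ is $F$-equivariantly homeomorphic to $\Omega_F$.
\end{proposition}

\begin{proof}
In $\Omega_F/F$, take a regular neighborhood of a wedge of circles representing a basis of $F$. The closure of its preimage in $S_F$ is a 3-ball $B''$. By Lemma \ref{lem:ball}(2), there is an equivariant homeomorphism $B'\to B''$. Put $C=S_F\setminus\inte B''$. This set is cellular, because its complement in $S_F$ is an open 3-cell. We have identified its frontier with $\partial B'=\partial B$, and
\begin{equation}\label{eq:sew}
B'\cup C\cong S_F\qquad\text{equivariantly.}
\end{equation}

In $\Omega$, equivariantly replace each $g(B\setminus\dinf F)$ by a copy of $C\setminus\dinf F$. This gives a 3-manifold $\Omega'$ on which $K$ acts freely, properly and cocompactly. Let $S'$ be its canonical compactification. Then $S'$ is the union of the compact set $S\setminus\bigcup_gg\inte B$ and a null family of disjoint copies $gC$ of $C$. We must show that $S'\cong S^3$.

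For a finite set $J\subset K/F$, let $S_J$ be obtained from $S$ by replacing $gB$ with $gC$ for $gF\in J$ only. At each replacement the sphere $g\partial B$ is bicollared, so its exterior is a ball. Every homeomorphism of a 2-sphere extends over the ball, so \eqref{eq:sew} and induction give $S_J\cong S^3$.

Let $Z_J$ be obtained from $S_J$ by collapsing each remaining ball $gB$ to a point. These balls are tame and form a null family, so $Z_J\cong S^3$ by Meyer's theorem \cite{Mey}. The natural map $S'\to Z_J$ is continuous, because the sets $gC$ form a null family. It exhibits $Z_J$ as the quotient of $S'$ that collapses each $gC$ with $gF\notin J$. Hence $S'$ is the inverse limit of the $Z_J$ along an exhaustion of $K/F$. Each bonding map collapses finitely many copies of $C$, so it is cell-like. By Lemma \ref{lem:three}(1), $S'\cong S^3$.

For $J=\{F\}$ we have $F$-equivariant cell-like maps
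\[S'\longrightarrow Z_J\longleftarrow S_J\cong S_F,\]
both injective over $C\supset\dinf F$. Apply Lemma \ref{lem:transport} twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}(2)]
Apply Theorem \ref{thm:sphere} to the $K$-sphere $S'$. Let $G_2$ be a torsion-free finite-index subgroup of the resulting group $\Gamma$ that contains $K$. Then $\dinf G_2\cong S^3$, and $F$ is quasi-convex in $G_2$. By Proposition \ref{prop:insert} and Lemma \ref{lem:transport}, $\dinf G_2\setminus\dinf F$ is equivariantly homeomorphic to $\Omega_F$.

Every finite-index subgroup of $G_2$ meets $K$ in a finite-index subgroup, so it contains $R$, and hence $F$. It has the same boundary as $G_2$, so Proposition \ref{prop:restrict} applies to it.
\end{proof}

\section{Manifold models in dimension five}\label{sec:five}

Let $G$ be torsion-free hyperbolic with $\dinf G\cong S^{n-1}$, and let $X$ be a finite classifying space. It is an $n$-dimensional Poincar\'e complex. We follow the strategy that \cite{FLW} uses for $n=3$. The existence theorem for homology manifolds, as corrected in the erratum to \cite{BFMW}, requires the following fact.

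\begin{lemma}\label{lem:spivak}
The Spivak fibration of $X$ has a topological bundle reduction.
\end{lemma}

\begin{proof}
Let $U\subset\R^N$ be a regular neighborhood of $X$ of large codimension, and let $U_0\subset\inte U$ be a smaller one. Let $p\colon\wt U\to U$ be the universal cover. Since $\wt U$ is contractible, the Spivak fibration is stably the fibration over $X$ associated with the $G$-space $\wt U/\partial\wt U\simeq S^{N-n}$.

Fix a small $\varepsilon>0$, and regard $S^N$ as the $\varepsilon$-ball modulo its boundary. Send $(u,v)\in\wt U\times\wt U_0$ to $p(u)-p(v)$ if $d(u,v)\leq\varepsilon$, and to the base point otherwise. This defines a $G$-invariant map
\[\mu\colon(\wt U/\partial\wt U)\wedge\wt U_0^{\,+}\to S^N,\]
where $\wt U_0^{\,+}$ is the one-point compactification. It induces Lefschetz duality on homology.

Attach a cone on $\dinf G$ to the contractible ENR $\wt U_0\cup\dinf G$. The result maps by equivariant maps, which are homotopy equivalences, both to $\wt U_0^{\,+}$ and to the suspension of $\dinf G$. So $\mu$ is a map of degree $\pm1$ between homotopy $N$-spheres. The Spivak fibration is therefore stably inverse to the fibration associated with the suspension of $\dinf G$. The latter is the fiberwise compactification of an $\R^n$-bundle, whose fiber is the open cone on $\dinf G$.
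\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Let $n\in\{4,5\}$ and $\pi=G\times\Z^{6-n}$. This group satisfies the Farrell--Jones conjectures needed for surgery, and $\mathrm{Wh}(\pi)=0$ \cite{BL}. Its classifying space $X\times T^{6-n}$ is a finite 6-dimensional Poincar\'e complex, which has a topological reduction by Lemma \ref{lem:spivak}. By \cite{BFMW} and \cite[Theorem 1.2]{BLW}, it is homotopy equivalent to a closed homology 6-manifold $M$.

The group $\pi$ has a $Z$-structure whose boundary is the join $S^{n-1}*S^{5-n}=S^5$ \cite{Tir}. This boundary can be attached to $\wt M$ as a $Z$-set \cite[Lemma 1.4]{Bes}. Adding an exterior collar gives a connected homology manifold with Euclidean open subsets, by Theorem \ref{thm:Z}(3). Since Quinn's index is local, $M$ has index 1. So we may take $M$ to be a closed manifold.

The infinite cyclic cover of $M$ corresponding to the last factor of $\pi$ is homotopy equivalent to the finite complex $X\times T^{5-n}$. As $\dim M=6$ and $\mathrm{Wh}(\pi)=0$, Farrell's theorem \cite{Far} shows that $M$ fibers over the circle with fiber homotopy equivalent to this complex. The fiber is a closed aspherical 5-manifold with fundamental group $G\times\Z^{5-n}$.
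\end{proof}

\begin{thebibliography}{BFMW96}
\small
\bibitem[Ago13]{Ago} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).
\bibitem[Arm71]{Arm} S.~Armentrout, \emph{Cellular decompositions of 3-manifolds that yield 3-manifolds}, Mem. Amer. Math. Soc. 107 (1971).
\bibitem[BL12]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012).
\bibitem[BLW10]{BLW} A.~Bartels, W.~L\"uck and S.~Weinberger, \emph{On hyperbolic groups with spheres as boundary}, J. Differential Geom. 86 (2010).
\bibitem[BW12]{BW} N.~Bergeron and D.~Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).
\bibitem[Bes96]{Bes} M.~Bestvina, \emph{Local homology properties of boundaries of groups}, Michigan Math. J. 43 (1996).
\bibitem[BM91]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).
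\bibitem[Bow12]{Bow} B.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem[BIM24]{BIM} C.~Bregman and M.~Incerti-Medici, \emph{On a generalization of Cannon's conjecture for cubulated hyperbolic groups}, arXiv:2406.08779.
\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Bro60]{Bro} M.~Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. 11 (1960).
\bibitem[BFMW96]{BFMW} J.~Bryant, S.~Ferry, W.~Mio and S.~Weinberger, \emph{Topology of homology manifolds}, Ann. of Math. 143 (1996); erratum, 200 (2024).
\bibitem[CF84]{CF} A.~Casson and M.~Freedman, \emph{Atomic surgery problems}, Contemp. Math. 35 (1984).
\bibitem[CJ94]{CJ} A.~Casson and D.~Jungreis, \emph{Convergence groups and Seifert fibered 3-manifolds}, Invent. Math. 118 (1994).
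\bibitem[Dav83]{Dav} M.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983).
\bibitem[DJ91]{DJ} M.~Davis and T.~Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991).
\bibitem[Far71]{Far} F.~T.~Farrell, \emph{The obstruction to fibering a manifold over a circle}, Indiana Univ. Math. J. 21 (1971).
\bibitem[FLW19]{FLW} S.~Ferry, W.~L\"uck and S.~Weinberger, \emph{On the stable Cannon conjecture}, J. Topol. 12 (2019).
\bibitem[Fre86]{Fre} M.~Freedman, \emph{A geometric reformulation of 4-dimensional surgery}, Topology Appl. 24 (1986).
\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.
\bibitem[Gab92]{Gab} D.~Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).
\bibitem[GMRS98]{GMRS} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).
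\bibitem[Gro93]{Gro} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem[Ha\"i15]{Hai} P.~Ha\"issinsky, \emph{Hyperbolic groups with planar boundaries}, Invent. Math. 201 (2015).
\bibitem[Kap99]{Kap} I.~Kapovich, \emph{A non-quasiconvexity embedding theorem for hyperbolic groups}, Math. Proc. Cambridge Philos. Soc. 127 (1999).
\bibitem[Kru05]{Kru} V.~Krushkal, \emph{Surgery and involutions on 4-manifolds}, Algebr. Geom. Topol. 5 (2005).
\bibitem[Mar13]{Mar} V.~Markovic, \emph{Criterion for Cannon's conjecture}, Geom. Funct. Anal. 23 (2013).
\bibitem[Mey63]{Mey} D.~Meyer, \emph{A decomposition of $E^3$ into points and a null family of tame 3-cells is $E^3$}, Ann. of Math. 78 (1963).
\bibitem[Ope26a]{OC} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, September 2026, github.com/openai/math.
\bibitem[Ope26b]{OT} OpenAI, \emph{A marked tensor obstruction to four-dimensional disk embedding}, preprint, September 2026, github.com/openai/math.
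\bibitem[Ope26c]{OP} OpenAI, \emph{A PD4 group without an aspherical manifold model}, preprint, September 2026, github.com/openai/math.
\bibitem[Ope26d]{OR} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, github.com/openai/math.
\bibitem[Osi06]{Osi} D.~Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem[P\'S09]{PS} P.~Przytycki and J.~\'Swi\k{a}tkowski, \emph{Flag-no-square triangulations and Gromov boundaries in dimension 3}, Groups Geom. Dyn. 3 (2009).
\bibitem[Qui82]{Q1} F.~Quinn, \emph{Ends of maps. III: Dimensions 4 and 5}, J. Differential Geom. 17 (1982).
\bibitem[Qui87]{Q2} F.~Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).
\bibitem[Swe01]{Swe} E.~Swenson, \emph{Quasi-convex groups of isometries of negatively curved spaces}, Topology Appl. 110 (2001).
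\bibitem[Tir11]{Tir} C.~Tirel, \emph{$\mathcal Z$-structures on product groups}, Algebr. Geom. Topol. 11 (2011).
\bibitem[Tra13]{Tra} H.~C.~Tran, \emph{Relations between various boundaries of relatively hyperbolic groups}, Internat. J. Algebra Comput. 23 (2013).
\bibitem[Wri72]{Wri} A.~Wright, \emph{Mappings from 3-manifolds onto 3-manifolds}, Trans. Amer. Math. Soc. 167 (1972).
\end{thebibliography}

\end{document}
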